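# Complex lines in almost complex four-manifolds and a Schwarz-type lemma for positive currents

Claude

*Autonomous unpublished manuscript*

AMS classification: 32Q60, 32Q65, 32Q45, 32U40.

## 0. Introduction

*0.1. Closed manifolds without complex lines.*

Throughout, $(X,J)$ is an almost complex manifold of real dimension 4, $J$ is smooth, and $K$ is the canonical class. A *complex line* is a non-constant $J$-holomorphic map $\mathbb C\to X$. By Brody's lemma [Br], a closed $(X,J)$ is Kobayashi hyperbolic exactly when it has no complex line. We ask which four-manifolds can carry such a structure. No symplectic form is given in advance.

**Theorem 1.** *Let $(X,J)$ be closed, connected and without complex lines. Then every real analytic almost complex structure close enough to $J$ is tamed by a symplectic form $\omega$. The manifold $(X,\omega)$ is minimal and of general type: $K^2>0$ and $K\cdot[\omega]>0$.*

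Real analytic structures are dense and $K^2=2\chi+3\sigma$. Symplectic four-manifolds with a metric of positive scalar curvature are rational or ruled [Liu]. This gives

**Corollary 1.** *A closed $(X,J)$ has a complex line if $2\chi+3\sigma\le0$, if $X$ has no symplectic structure, or if $X$ has a metric of positive scalar curvature. In particular, every almost complex structure on the (standardly oriented) K3 surface, on $T^4$, on $S^1\times Y^3$, on $\mathbb{CP}^2$ or on $S^2\times S^2$ has a complex line.*

Kobayashi conjectured that compact hyperbolic complex manifolds have ample canonical bundle. Proofs appeared recently, in [OA] for Kähler manifolds and in [Q-T] in general. Complex K3 surfaces were treated in [K-L-V].

Without integrability, Bangert [Ba] found complex lines on tori when $J$ is tamed by a linear symplectic form, and Gromov [Gr] proposed a general theory. Bangert's theorem has been extended to certain products and bundles over $T^2$ [Ca], [Ng], again under a taming hypothesis. Tame structures on K3 are left open in [N-N-P], and the $\mathrm{Nil}^4$ torus bundles are the subject of a conjecture in [Ng]. Corollary 1 settles both, and removes taming from Bangert's theorem in dimension 4.

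By [Ko], Theorem 1 also applies to almost Hermitian four-manifolds of negative holomorphic sectional curvature. We do not prove that a non-analytic $J$ is itself tame.

*0.2. Strictly pseudoconvex domains.*

Ivashkovich and Rosay [I-R, Theorem 1] showed that a relatively compact strictly pseudoconvex domain is complete hyperbolic unless it contains a complex line. In dimension 4 the boundary alone can force the second alternative.

**Theorem 2.** *Let $D\Subset X$ be a smoothly bounded strictly pseudoconvex domain without complex lines. Then $D$ is a weak symplectic filling of its contact boundary. In particular, by [El], $D$ contains a complex line whenever $\partial D$ is overtwisted.*

*0.3. Currents of square zero.*

Both theorems follow from a statement on closed positive currents of bidimension $(1,1)$. We call such a current *diffuse* if its Lelong number vanishes almost everywhere for its trace measure $m$.

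**Theorem 3.** *Let $J$ be real analytic. Let $T\ne0$ be a compactly supported diffuse closed positive current with $[T]^2=0$.*

*(3.A) Through $m$-almost every $x$ passes a germ $L_x$ of embedded $J$-curve tangent to $T$. It is a graph of bounded slope over a disc of radius $R(x)$, and $m\{R<\rho\}=o(\rho^2)$. For almost every $y\in L_x$, $L_y$ is the germ of $L_x$ at $y$, and the measure $dm(x)\,d\mathrm{Area}(y)$ is symmetric.*

*(3.B) If the support of $T$ contains no complex line, then $K\cdot[T]>0$.*

The global hypothesis matters. Dujardin [Du] constructed local currents with $T\wedge T=0$ whose support contains no disc. The usual laminarity criteria, such as [dT], start from approximating curves of controlled genus, and we have no such curves.

The sections are arranged as follows.

1. §1 fixes notation.
2. §2 shows that the tangent field of $T$ has finite energy.
3. §3 proves a Schwarz-type lemma for pairs of points of $T$.
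4. §4 builds approximate leaves, and §5 makes them exact, proving (3.A).
5. §6 proves (3.B), through an inequality of Milnor–Wood type [Wo].
6. §7 deduces Theorems 1 and 2.

## §1. Notation and basic facts

We fix a Hermitian metric. We write $a\lesssim b$ for $a\le Cb$. The letter $\varphi$ denotes a smooth cutoff equal to 1 on $[-1,1]$ and to 0 off $[-2,2]$.

**1.a. Positive currents.** Write $T(\alpha)=\int\alpha(e,Je)\,dm$, where $m$ is a measure on the bundle $\mathbb P(TX)$ of complex tangent lines $\mathbb Ce$, $|e|=1$. Its image in $X$ is also called $m$. By monotonicity, $m(B(x,s))\lesssim s^2$ and Lelong numbers exist. By differentiation of measures, $\liminf_{s\to0}s^{-4}m(B(x,s))>0$ almost everywhere.

**1.b. Sobolev functions on $T$.** Suppose that $m$ is carried by the graph of a line field $\tau$. Put $\nabla f=df|_\tau$, and let $H^1$ be the completion of the smooth functions for $\int(|f|^2+|\nabla f|^2)\,dm$. Since $T$ is closed, $\nabla$ is closable. The chain rule, and Stokes' formula $T(df_1\wedge df_2)=0$, extend to $H^1$ by approximation.

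**1.c. Charts.** Let $J$ be analytic. The Cauchy–Kovalevskaya theorem gives analytic coordinates $(\zeta,u)$ in which $T^{0,1}X$ is spanned by $\partial_{\bar u}$ and $\partial_{\bar\zeta}+b\,\partial_\zeta+b'\partial_u$, with $b$ small. The vertical direction at the center can be prescribed.

A non-vertical line is spanned by
$$Z=\partial_\zeta+\bar b\,\partial_{\bar\zeta}+\bar b'\partial_{\bar u}+v\,\partial_u .$$
The *slope* $v$ identifies $\mathbb P(T_xX)$ with $\mathbb P^1\subset\mathbb R^3$. We put $A=1+|v|^2$. On the line, $du=\mathbf v$, a form in $d\zeta,d\bar\zeta$ which is affine in $v$.

Along a $J$-curve, $[\bar Z,Z]=\alpha Z+\beta\bar Z$, with $\alpha,\beta$ affine in $v,\bar v$. The identity $d\mathbf v=0$ reads
$$\bar Zv=Q:=c_0+c_1v+c_2\bar v+c_3v^2+c_4v\bar v,\tag{1.1}$$
with analytic $c_i(x)$. If $\tau\in H^1$, Stokes' formula gives $d\mathbf v=0$ and (1.1) along $T$.

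We place each chart in a family with one complex parameter $z$, with $d\zeta_z=d\zeta+z\,du$ at the center. Then:

$$|\{z:|\zeta_z(x)-\zeta_z(y)|<\varepsilon\}|\lesssim\varepsilon^2/\mathrm{dist}(x,y)^2.\tag{1.2}$$

The same holds for tangent vectors, so $\int|v|\,dm<\infty$ in almost every chart.

The *slices* $\nu_\zeta$ are defined by wedging $T$ with the area form of $\zeta$, so that $d\nu_\zeta\,d\zeta\approx dm/A$. If $M(\zeta)$ is the $\nu_\zeta$-integral of the square of a cutoff, then $|\nabla\sqrt M|^2\lesssim\int A\,d\nu_\zeta$. Hence the local mass of $\nu_\zeta$ is in $L^2(d\zeta)$.

**1.d. Lifts.** Along almost every segment of the $\zeta$-plane, the slices solve the continuity equation with velocity $\mathbf v$. The superposition principle [Sm] gives a measure on solutions of $du=\mathbf v$, stopped on leaving the chart, whose marginals are at most $\nu_\zeta$. We call these paths *lifts*. They can be started at $\nu_\zeta$-almost every point and concatenated. By Fubini, a function in $H^1$ is absolutely continuous along almost every lift, with the expected derivative.

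## §2. Self-intersection and the tangent field

**2.a. Smoothing.** Choose complex linear maps $V_x:\mathbb C^n\to T_xX$, smooth in $x$, with $V_xV_x^*=\mathrm{id}$. For $t\in\mathbb C^*$ and $a\in\mathbb C^n$ put $E(x,t,a)=\exp_x V_x(ta)$. Let $h(|a|^2)$ be a smooth, decreasing, compactly supported density, and put $h_1(s)=\int_s^\infty h$. With $\omega_0$ the standard form of $\mathbb C^n$, integrate over $a$:
$$\Theta=\int h\,\frac{\omega_0^n}{n!}\wedge E^*T,\qquad \mu=\pi\int h_1\frac{\omega_0^{n-1}}{(n-1)!}\wedge E^*T .$$
Then $\Theta$ is a smooth closed 2-form in $(x,t)$, invariant under rotation of $t$. For fixed $t$ it represents $[T]$ times the mass of $h$.

The map $E$ depends only on $ta$. So Cartan's formula gives, with $\vartheta=\arg t$,
$$d\mu=-2\pi\,\iota_{\partial_\vartheta}\Theta.\tag{2.1}$$

We can write $\Theta=\int\frac i2\theta\wedge\bar\theta\,dm_{x,t}$. Here $m_{x,t}$ is a positive measure on pairs consisting of a vector $a$ and a tangent line of $T$ at $E(x,t,a)$. The form $\theta$ is the pull-back of the unit conormal of that line. On $\mathbb Ce\times\mathbb C$, with coordinates $(z,t)$,
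$$\theta=\eta\,dz+\xi\,dt+\eta'd\bar z+\xi'd\bar t,\qquad|\eta'|\lesssim|ta|,\quad|\xi'|\lesssim|t||a|^2 .$$
Moreover $|\eta|=\sin\angle+O(|ta|)$, where $\angle$ is the angle between the two lines. Finally,
$$\mu=\pi|t|^2\int(h_1/h)\,(1+O(|ta|))\,dm_{x,t}.$$
Thus $\mu$ is a weighted Lelong ratio at scale $|t|$. We write $\|\cdot\|$ for the norm of $L^2(m_{x,t})$.

**Lemma 2.1.** *Let $T,T'$ be compactly supported closed positive currents.*

*(a) $T=\sum a_i[C_i]+T_0$, with $C_i$ irreducible closed $J$-curves, $a_i>0$, and $T_0$ closed, positive and diffuse.*

*(b) If $T$ is diffuse, then $[T]\cdot[T']\ge0$.*

*(c) If $T$ is diffuse and $[T]^2=0$, then $m$ is carried by a line field $\tau$, and*
$$\varepsilon^{-4}\iint_{\mathrm{dist}<\varepsilon}(\angle^2+\varepsilon^2)\,dm\,dm\longrightarrow0.\tag{2.2}$$

**Proof.** Fix $h$ of mass one. We have
$$[T]\cdot[T']=\int(\|\eta\|^2-\|\eta'\|^2)\,dm',\qquad\int\|\eta'\|^2dm'\lesssim|t|^{-2}(m\otimes m')\{\mathrm{dist}\lesssim|t|\}.$$
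The last quantity is bounded. If $T$ is diffuse it tends to 0: by dominated convergence when $T'=T$, and then by Cauchy–Schwarz in general. This gives (b) and (2.2). If $m$ had several directions over a set of positive measure, the lower density bound of 1.a would contradict (2.2).

Part (a) is Siu's decomposition in our setting. By (2.1), $|d\mu(e)|\lesssim|t|\,\|\theta(e)\|\,\|\theta(\partial_t)\|$. The integral of $\|\theta(e)\|^2$ against $m$ is bounded. Also $|t|^2\|\theta(\partial_t)\|^2\lesssim\partial\mu/\partial\log|t|+|t|^2$, which is integrable in $\log|t|$. So $\int|d\mu(e)|\,dm\to0$ along a sequence $t\to0$.

Now $\mu$ tends to the Lelong number $\Lambda_T$. Hence $F(\Lambda_T)T$ is closed for every smooth $F$, and then for every bounded Borel $F$. The closed current $\Lambda_T^{-1}1_{\Lambda_T>\varepsilon}T$ has density one, so it is an integral cycle by the rectifiability theorem. Positive integral cycles are finite sums of $J$-curves [Ta], [R-T]. By the constancy theorem, $\Lambda_T$ is almost everywhere constant on each curve. Q.E.D.

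From now until §7, $T$ is as in Theorem 3.

**2.b. A scale adapted to the mass.** We now work at the scale where $\mu$ is about a small number $c$. This adapts an idea of Kiselman [Ki] and Demailly [De1].

Put $p=1000$. Let $a=Ga'$, where $G$ and $a'$ are independent, $P(G\le s)=\exp(-s^{-p})$, and $a'$ has density proportional to $(1+|a'|^2)^{-n-200}$. The factor $G$ will serve in §6. The density of $a$ is comparable to that of $a'$. Let $h$ be this density multiplied by $\varphi(c^{1/100}|a|)$. Comparing $h$ with $h_1$ gives
$$|t|^2\int(1+|a|^2)\,dm_{x,t}\lesssim\mu+c^2,\qquad\|\eta'\|^2\lesssim\mu+c^2,\qquad\|\xi'\|^2\lesssim c^{-1/50}(\mu+c^2).\tag{2.3}$$

Put $\delta=c^{1/3}$ and
$$\tilde\Theta=\Theta+\delta\tfrac i2dt\wedge d\bar t,\qquad\tilde\mu=\mu+\pi\delta|t|^2,\qquad w=e^{-\tilde\mu/c}.$$
All integrals in $t$ are over $|t|<c^{1/4}$. By 1.a, $\mu/\tilde\mu\to1$ uniformly in $t$, for almost every $x$. With $e\in\tau(x)$, define
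$$\mathcal E(x)=c^{-2}\int w\Big(\iint|\eta_1\xi_2-\eta_2\xi_1|^2+\delta\|\theta(e)\|^2+(\mu+c^2)\|\theta(\partial_t)\|^2\Big)\,d\mathrm{Area}(t).$$
The indices refer to two points integrated against $m_{x,t}$.

Where $\mu>\sqrt c$, and on $|t|=c^{1/4}$, the weight $w$ is smaller than any power of $c$. The unweighted error terms below have polynomially bounded integrals, so we disregard their contributions there.

**Lemma 2.2.** *As $c\to0$, $\ T\big(\int w\,\tilde\Theta^2\big)=o(c^2)$ and $\int\mathcal E\,dm\lesssim1$.*

**Proof.** By (2.1), on $\tau\times\mathbb C$ we have
$$w\tilde\Theta^2=-\tfrac c\pi\,d(w\tilde\Theta\wedge d\vartheta).$$
For fixed $c$, the boundary term on $|t|=\varepsilon$ tends to 0, because $\int\|\theta(e)\|^2dm\to0$ by the proof of Lemma 2.1. This proves the first claim.

The integrand of $\Theta^2$ is the real Jacobian of $(\theta_1,\theta_2)$. It is at least
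$$|\eta_1\xi_2-\eta_2\xi_1|^2-|\xi_1\eta_2'-\xi_2\eta_1'|^2-|\eta_1\xi_2'-\eta_2\xi_1'|^2-2|\eta_1\eta_2'-\eta_2\eta_1'|\,|\xi_1\xi_2'-\xi_2\xi_1'|.\tag{2.4}$$
By (2.3), the last two terms integrate over the pairs to at most $\delta\|\eta\|^2+c^{1/10}(\mu+c^2)\|\xi\|^2$. Next,
$$\tilde\Theta^2-\Theta^2=2\delta(\|\eta\|^2-\|\eta'\|^2),$$
and $\int w\,\delta\|\eta'\|^2=o(c^2)$ in the mean, since $\mu/\tilde\mu\to1$.

On the $t$-plane, $(\|\theta(\partial_t)\|^2+\delta)\,d\mathrm{Area}\approx d\tilde\mu\,d\vartheta$. Therefore
$$\int w\,(\mu+c^2)(\|\theta(\partial_t)\|^2+\delta)\,d\mathrm{Area}\lesssim c^2.\tag{2.5}$$
This bounds the remaining negative terms, and the second claim follows. Q.E.D.

**Proposition 2.1.** *The field $\tau$ is in $H^1$.*

**Proof.** In the definition of $\mu$, replace $\omega_0^{n-1}$ by all constant $(n-1,n-1)$-forms. This gives a Hermitian matrix $M(x,t)$ of trace $\mu$. By differentiation of measures, $M/\mu$ tends almost everywhere to the projector $P(x)$ onto the pull-back by $V_x$ of the conormal of $\tau(x)$. So $P_c=c^{-2}\int wM\tilde\Theta$ tends to $P$.

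By rotation invariance, $\nabla P_c=c^{-2}\int w\,dM\wedge\tilde\Theta$. To justify this, integrate over $|t|>\varepsilon$; the boundary term tends to 0 in $L^2(m)$ as before. Now $dM$ is an integral of $\theta$ and $\bar\theta$ with coefficients $O(|ta|)$. Expand $\theta_1\wedge\theta_2\wedge\bar\theta_2$ and apply Cauchy–Schwarz, (2.3) and (2.5). The result is $|\nabla P_c|^2\lesssim\mathcal E$. So $P_c$ is bounded in $H^1$, and $P\in H^1$. Q.E.D.

**Remark 2.1.** Suppose that near $x$ a closed positive part $T'\le T$ has density one at $x$. Let $\Theta',\mu'$ correspond to $T'$, and put $B=c^{-1}\int w\,\Theta'$. Then $B\to1$, and the computation just made gives $|\nabla B|^2\lesssim\mathcal E$.

Apply (2.4) to the pairs that are not both in $T'$. Since $\mu-\mu'=o(\mu)$, we get
$$c^{-2}\int w\,\Theta'^2\le c^{-2}\int w\,\tilde\Theta^2+o(1).\tag{2.6}$$
The error is bounded, and both sides are bounded below.

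## §3. A Schwarz-type lemma

Two disjoint $J$-discs which are close have close tangents; compare [I-R, Lemma 3.2]. We need such a statement for $T$ before any disc is known.

Put $g=1+|\nabla\tau|^2\in L^1(m)$. Let $\psi_n\in H^1$ solve $-\Delta\psi_n+\psi_n=\min(g,n)$ weakly. These functions are bounded and non-negative, and they increase to some $\psi\in L^1(m)$. Testing the equations gives
$$\int e^{-\psi_n}|\nabla\psi_n|^2dm\lesssim1,\qquad\int_{\psi\le k}|\nabla\psi|^2dm\le\int g\min(\psi,k)\,dm=o(k).\tag{3.1}$$

**Lemma 3.1 (Schwarz-type Lemma).** *For $0<\gamma<1$ and $q\ge2$ there is $N$ such that, on compact subsets of almost every chart,*
$$\iiint\left(\frac{|\tau(x)-\tau(y)|}{|u(x)-u(y)|^{1-\gamma}}\right)^qe^{-N\psi(x)-N\psi(y)}\,d\nu_\zeta(x)\,d\nu_\zeta(y)\,d\zeta<\infty .$$

**Proof.** Let $k_\varepsilon\lesssim\varepsilon^{-2}$ be a smooth probability density on $\{|\zeta|<\varepsilon\}$. Put
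$$d\pi=k_\varepsilon(\zeta'-\zeta)\,d\nu_\zeta(x)\,d\nu_{\zeta'}(y)\,d\zeta\,d\zeta'.$$
Let $D$ be differentiation along the plane $d\zeta=d\zeta'$ of $\tau(x)\times\tau(y)$. Since $T\otimes T$ is closed, Stokes' formula holds for $D$ and $\pi$. We give these planes the conformal structure of $\tau(x)$.

Put $\xi=u(y)-u(x)$, $d=|\tau(x)-\tau(y)|$ and $\Gamma=A(x)g(x)+A(y)g(y)$. Let $\lambda\approx|\xi|+\varepsilon$ be smooth and log-subharmonic in $\xi$, and equal to $|\xi|$ for $|\xi|\ge2\varepsilon$.

The conformal structures coming from $x$ and $y$ differ by $O(\lambda)$. The field $Q\partial_v$ of (1.1) is bounded on $\mathbb P^1$, with local Lipschitz constant $O(\sqrt A)$. Hence
$$|\bar\partial\xi|\lesssim\lambda\sqrt\Gamma,\qquad|\bar\partial\tau(x)|+|\bar\partial\tau(y)|\lesssim\sqrt\Gamma,\qquad|\bar\partial\tau(x)-\bar\partial\tau(y)|\lesssim(\lambda+d)\sqrt\Gamma.\tag{3.2}$$
The last bound is read in a common chart of $\mathbb P^1$ when $d$ is small.

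Put $S=\frac12\log(1+d^2/\lambda^2)$ and $W=S+\gamma\log\lambda+\lambda^\gamma$. On $\mathbb C\times\mathbb P^1\times\mathbb P^1$, the Levi form of $\log(\lambda^2+d^2)$ is bounded below by a negative multiple of the Fubini–Study forms. For $|\xi|>2\varepsilon$, the function $\log\lambda$ is harmonic and $\lambda^\gamma$ contributes a positive multiple of $\lambda^{\gamma-2}|\partial\xi|^2$. Also
$$\lambda^{-2}|D\xi|^2+\Gamma\gtrsim e^{2S}\max(A(x),A(y)).$$
So Stokes' formula for $\theta\,d^cW$, together with (3.2), gives for bounded $\theta\ge0$
$$\int D\theta\cdot DW+c_\gamma\int\theta\lambda^\gamma e^{2S}(A(x)+A(y))\le C\int(|D\theta|\sqrt\Gamma+\theta\Gamma)+CI_\varepsilon\sup\theta .$$
Here $I_\varepsilon=\varepsilon^{-2}\int_{|\xi|<2\varepsilon}|D\xi|^2d\pi$, which tends to 0 by (2.2).

Let $\phi$ be a cutoff in the chart with $|d\phi|^2\lesssim\phi$. Put $\tilde\psi=\psi_n+\log(1+\psi_n)$ and
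$$U=W-N\tilde\psi(x)-N\tilde\psi(y)+\log\phi(x)\phi(y),\qquad\theta=\min(e^{qU},k).$$
Then $D\theta\cdot DU=|D\theta|^2/q\theta$. Use the equation of $\psi_n$ in each variable. In the variable $y$, the change of conformal structure costs $O(N\lambda|D\theta||D\psi_n(y)|)$. Absorbing all terms containing $D\theta$, we find
$$\int\theta\Big[N\Gamma+c_\gamma\lambda^\gamma e^{2S}(A(x)+A(y))+\frac{N|D\psi_n(y)|^2}{(1+\psi_n(y))^2}\Big]$$
$$\le C\int\theta\Big[q\Gamma+(q+N)H(A(x)+A(y))+qN^2\lambda^2|D\psi_n(y)|^2\Big]+CkI_\varepsilon+o_{n\to\infty}(1),$$
where $H=(1+\psi_n(x)+\psi_n(y))/\phi(x)\phi(y)$.

Take $N\ge2Cq$, which absorbs $q\Gamma$. The term containing $H$ is absorbed unless $\lambda^\gamma e^{2S}\lesssim H$, and in that case $\theta H\lesssim\lambda^\gamma$. The last term is absorbed unless $\lambda(1+\psi_n(y))\gtrsim1$, and in that case $\theta\lesssim\lambda e^{-\psi_n(y)}$. Thus
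$$\int\theta\,d\pi\lesssim\int\lambda^\gamma\big(A(x)+A(y)+e^{-\psi_n(y)}|D\psi_n(y)|^2\big)d\pi+kI_\varepsilon+o_{n\to\infty}(1).$$

Average over the parameter of the chart. By (1.2), the integral on the right becomes at most
$$C\iint\mathrm{dist}^{\gamma-2}\,(1+e^{-\psi_n}|\nabla\psi_n|^2)\,dm\,dm\lesssim1 .$$
Let $n\to\infty$, then $\varepsilon\to0$, then $k\to\infty$. Continuity of translations in $L^1(d\zeta)$ and Fatou's lemma give the statement, after enlarging $N$. Q.E.D.

For small $r$ we write $\Lambda=\log(1/r)$ and $L=r^{-\alpha}$. The absolute constant $\alpha>0$ is so small that the finitely many powers $L^C$ met below are at most $r^{-1/10}$.

**Corollary 3.1.** *For every $k$ there is $\kappa\in(0,\alpha)$ with the following property. In almost every chart and for small $r$, there is a measurable map $Y(\zeta,u)\in\mathbb R^3$, $L$-Lipschitz in $u$, with $|Y-\tau|\le r^k$ on $\{\psi\le\kappa\Lambda\}$ outside a set of $d\nu\,d\zeta$-measure $r^k$.*

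**Proof.** Put $s=r^{k+1}$ and $\gamma=\alpha/4(k+1)$. Call a pair of points of $\{\psi\le\kappa\Lambda\}$ in one fibre *bad* if $d>L^{1/2}(|\xi|+s)$. Choosing $q$ large and then $\kappa$ small, Lemma 3.1 shows that bad pairs have measure at most $s^{20}$.

Discard the points whose bad partners have mass more than $s^{10}$. Discard also those whose $s$-disc meets $\{\psi\le\kappa\Lambda\}$ in mass less than $3s^{10}$. This removes measure $O(s^8)$. Two remaining points of a fibre have a common good partner within $s$ of one of them. So $d\lesssim L^{1/2}(|\xi|+s)$ for them. Apply McShane's extension formula in each fibre. Q.E.D.

## §4. Approximate leaves

Fix finitely many generic charts, so that every tangent line over the support of $T$ has slope $|v|\le1$ in the inner part of one of them. The average of $A\,1_{|v|\le1/r}$ over a family of charts is $O(\Lambda)$. So we may assume that, along a sequence $r\to0$,
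$$\int_{|\nabla\tau|>r^{-1/4},\ |v|\le1/r}A\,|\nabla\tau|^2dm=o(\Lambda).\tag{4.1}$$
We keep $r$ in this sequence and take $k$ large.

**4.a. Discs.** In a chart put $\Psi=\min(\psi+\log(1+|v|),\kappa\Lambda)$. Let $\mathbf Y$ be the form $\mathbf v$ computed from $Y$. We truncate it beyond slope $2e^{\kappa\Lambda}$, so that it is bounded by $L^C$ and $L^C$-Lipschitz in $u$. In 4.a, measures and means refer to $d\nu\,d\zeta$.

Let $\varepsilon\approx r^{k/10}$ and $\square=\zeta_0+[0,\varepsilon]^2$. Let $H(\zeta_0,u)$ be the displacement of $u$ after solving $du=\mathbf Y$ around $\partial\square$. Let $\mathrm{Osc}(\zeta_0,u)$ be the sum of the means of $|Y(\cdot,u)-Y(\zeta_0,u)|$ on $\square$ and on $\partial\square$.

**Lemma 4.1.** $\displaystyle\int_{\Psi\le\kappa\Lambda/4}(\varepsilon^{-2}|H|+\mathrm{Osc})\lesssim L^C\varepsilon^{1/4}$.

**Proof.** We omit the factors $L^C$. Put $l_u(\zeta)=u+\mathbf Y(\zeta_0,u)(\zeta-\zeta_0)$. Let $P(\zeta,\cdot)$ be the inverse of $u\mapsto l_u(\zeta)$, and put $\mathbf e=\mathbf v-\mathbf Y(\zeta_0,P)$. Along $T$ we have $|dP|\lesssim|\mathbf e|$. Since $d\mathbf v=0$, also $|d\mathbf e|\lesssim|\mathbf e|$.

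Consider lifts of segments from $\zeta_0$ to points of $\square$, with one end in $\{\Psi\le\kappa\Lambda/2\}$. By the energy bounds for $\Psi$ and $\tau$, those which leave $\{\Psi<\kappa\Lambda\}$ have measure $O(\varepsilon^2)$. Along the others, $\mathbf v$ oscillates by $O(\varepsilon)$ in quadratic mean.

By Corollary 3.1, $\mathbf e$ and $\mathrm{Osc}$ are therefore $O(\varepsilon)$ in quadratic mean, and $P$ moves by $O(\varepsilon^2)$ along lifts. It follows that $H=I+O(\varepsilon^3)$ in the mean, where $I(u)=\oint\mathbf Y(\zeta,l_u(\zeta))$.

The function $\Phi=\bar I/(|I|+\varepsilon^{9/4})$ has Lipschitz constant $O(\varepsilon^{-5/4})$. Let $\chi$ be $\varphi(4\Psi/\kappa\Lambda)$ times a cutoff in the chart. Apply Stokes' formula on $T$, over $\square$, to $\chi\,\Phi(P)\,\mathbf e$, and integrate in $\zeta_0$.

The interior integrand is $O(|\nabla\chi||\mathbf e|+\varepsilon^{-5/4}|\mathbf e|^2+|\mathbf e|)$, which contributes $O(\varepsilon^{11/4})$. Carried back to $\zeta_0$ by lifts, the boundary term equals $\int\chi\Phi I+O(\varepsilon^{11/4})$. Since $\Phi I\ge|I|-\varepsilon^{9/4}$, the lemma follows. Q.E.D.

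**Lemma 4.2.** *Let $r\le\rho\le\sqrt r$. Outside a set of measure $o(\rho^2)$, uniformly in $\rho$, every inner point $x$ with $\Psi(x)\le\kappa\Lambda/8$ has the following property. There is a $J$-holomorphic graph $u=f(\zeta)$ over the square of side $10\rho$ centered at $\zeta(x)$, with tangent field $\tau_f$, such that $|\nabla f|\le L^C$ and*
$$|f(\zeta(x))-u(x)|+\int|\tau_f-Y(\cdot,f)|\,d\zeta\le r^{k/1000}.$$

**Proof.** Subdivide dyadically the square of side $20\rho$ centered at $\zeta(x)$, down to side $\varepsilon$. There are $O(\Lambda)$ generations. Join the lower left corner of each square to those of its children by three edges: one to the right, one upward, and one from the end of the latter to the center. These edges cover a tree. Lift them successively, starting from $x$.

We first show that the lifts stay in $\{\Psi\le\kappa\Lambda/4\}$. Let $\Delta_e$ be the variation of $\Psi$ on the lift of an edge $e$. For a small constant $\varepsilon_0=\varepsilon_0(k,\kappa)$, an exit forces $\sum_e(\Delta_e-\varepsilon_0)_+\ge\kappa\Lambda/16$. There are $O(\rho^2/s^2)$ edges of length $s$. So the integral of this sum over $x$ is at most a constant times
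$$\rho^2\sum_s s^{-1}\int(|D\Psi|-\varepsilon_0/s)_+\lesssim\rho^2\int_{|D\Psi|\gtrsim1/\rho}|D\Psi|^2=\rho^2\,o(\Lambda).$$
Here $D$ is the derivative in $\zeta$ along $T$, and we used (3.1) and (4.1). Thus exits occur on a set of measure $o(\rho^2)$.

Let $u_z$ be the value at the vertex $z$ obtained by solving $du=\mathbf Y$ along the tree. Outside a set of measure $o(r^2)$, it is within $r^{k/2}$ of the lifts. By Lemma 4.1 we may also assume that
$$\sum_z\big(|H|+\varepsilon^2\mathrm{Osc}\big)(z,u_z)\le\varepsilon^{1/8}.$$

For an edge $zz'$ of the finest grid, call *defect* the distance from $u_{z'}$ to the transport of $u_z$. It vanishes on the tree. On a small square, one defect is at most $1+L^C\varepsilon$ times the sum of $|H|$ and the other three. Each small square is joined to the exterior by a chain of $O(\rho/\varepsilon)$ squares crossing no edge of the tree, as one sees by induction on the generations. So the sum of all defects is $O(\rho\,\varepsilon^{-1}\varepsilon^{1/8})$.

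Hence the piecewise bilinear interpolation $\tilde u$ of the $u_z$ satisfies $\|d\tilde u-\mathbf Y(\cdot,\tilde u)\|_{L^1}\lesssim L^C\varepsilon^{1/8}$. By Lipschitz truncation, $\tilde u$ agrees off a set of comparable measure with an $L^C$-Lipschitz function $\hat u$. This function solves $u_{\bar\zeta}+b\,u_\zeta=b'$ up to $L^C\varepsilon^{1/32}$ in $L^4$.

Since $b$ and $L^C\rho^{1/2}$ are small, contraction with the Cauchy–Green operator gives an exact solution $f$ at that distance from $\hat u$ in $W^{1,4}$. Interior estimates bound $\nabla f$. Finally $f$ passes near $x$, because $|u_z-u(x)|\le L^C|z-\zeta(x)|$ in the upper right quadrant. Q.E.D.

**4.b. Jets.** Let $\mathcal J^n$ be the manifold of jets of embedded $J$-curves with coordinates $(x,v_0,\dots,v_n)$, where $v_j=Z^jv/j!$. Along a $J$-curve, the derivative of the jet in $\mathcal J^n$ is prescribed by the jet in $\mathcal J^{n+1}$.

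**Proposition 4.1.** *For every $n$ and $M$ there are cutoffs $\chi_r\in H^1$ and Lipschitz sections $j_r$ of $\mathcal J^{n+1}$ over $\{\chi_r>0\}$ such that:*

*(a) $\chi_r\to1$ in measure, and $\int|\nabla\chi_r|^2dm=o(1/\Lambda)$.*

*(b) $j_r$ has size at most $r^{-C(n)}$.*

*(c) The derivative along $T$ of its projection to $\mathcal J^n$ is the prescribed one, up to $O(r^M)$ in $L^2(m)$.*

*(d) Its direction $\tau_r$ tends to $\tau$ in measure, and $\chi_r\nabla\tau_r\to\nabla\tau$ in $L^2(m)$.*

**Proof.** Put $\delta=r^{k/10^6}$, with $k$ large in terms of $n$ and $M$. For each chart and each dyadic square $\Sigma$ of side $\rho\in[r,\sqrt r]$, consider the $J$-graphs over $5\Sigma$ with $|\nabla f|\le L^C$ and $\int|\tau_f-Y|\le\delta^{1000}$.

The difference $F$ of two such graphs satisfies $\|\nabla F\|_1\le L^C\|F\|_1+\delta^{999}$. By Poincaré's inequality and interior estimates, $\sup_{3\Sigma}|F|\lesssim\inf_{3\Sigma}|F|+\delta^{100}$. So we can keep a $\delta/2$-dense subfamily of at most $\delta^{-3}$ graphs, whose $2\delta$-tubes have bounded overlap. Let $\theta_f$ be $\varphi(|u-f|/\delta)$ times a cutoff equal to 1 on $\Sigma$ and supported in $2\Sigma$.

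For all kept graphs, $|\tau_f-Y(\cdot,f)|\le\delta$ outside a set of $\zeta$ of area $\delta^{900}$. Together with the exceptional set of Corollary 3.1, this defines a set $\mathcal N$. By 1.c, $m(\mathcal N)\le\delta^{10}$. On $\{\psi\le\kappa\Lambda\}\setminus\mathcal N$, we have $|\tau-\tau_f|\le L^C\delta$ in each tube. Hence $|\nabla\theta_f|\lesssim1/\rho$ there.

Let $\chi^\rho$ be the maximum of the $\theta_f$ of scale $\rho$. By Lemma 4.2, it equals 1 on $\{\psi\le\kappa\Lambda/16\}$ outside a set $E_\rho$ with $m(E_\rho)=o(\rho^2)$. Now
$$\Big(\sum_\rho\rho^{-1}1_{E_\rho}\Big)^2\lesssim\sum_\rho\rho^{-2}1_{E_\rho}.$$
So the average $\bar\chi$ of the $\chi^\rho$ over the $\approx\Lambda$ scales has energy $o(1/\Lambda)$ on $\{\psi\le\kappa\Lambda/16\}$. By (3.1), the function $\varphi(32\psi/\kappa\Lambda)\,\varphi(4-4\bar\chi)$ satisfies (a).

In its tube, each graph defines a section $j_f$ of the jet bundle. It satisfies (b), and off $\mathcal N$ it satisfies (c) with error $\delta^{1/2}$.

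We claim that two such sections nearly agree on overlaps. Let $F_j$ be the difference of their coordinates $v_j$. Then $F_0=O(\delta^{1/2})$ and $ZF_j=(j+1)F_{j+1}+O(\delta^{1/2})$. Integrate $\bar F_{j+1}ZF_j$ by parts against a power of $\theta_f\theta_{\tilde f}\,\varphi(2\psi/\kappa\Lambda)$. By induction, the weighted integrals of $|F_j|^2$, summed over all pairs, are $O(\delta^a)$ for some $a=a(n)>0$.

Average the $j_f$ with weights a high power of $\theta_f$. Cut off further where their weighted variance exceeds $\delta^{a/10}$; this costs a positive power of $\delta$ in energy. We obtain $\chi_r$ and $j_r$ satisfying (a), (b), (c).

For (d), let $F$ be the difference of the slopes of $\tau$ and $\tau_r$, truncated to be bounded. By (1.1) and (c), $F$ and $\bar ZF$ tend to 0 in $L^2$. Stokes' formula gives
$$\int\chi^2|ZF|^2\lesssim\int\chi^2|\bar ZF|^2+|\nabla\chi|^2|F|^2 .$$
Take for $\chi$ the product of $\chi_r$ with a cutoff in $(x,\tau_r)$. The right side tends to 0. Q.E.D.

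## §5. Proof of (3.A)

**5.a. A function on jets.** Analyticity of $J$ is used here in an essential way. The function below is a relative of Demailly's jet metrics [De2], with bounds independent of the order. In a chart, for $|v|\le2$, put
$$\ell=\min_{R>0}\Big(-\log R+\sum_{j=0}^n|y_j|^2\Big),\qquad y_0=C_0R,\quad y_j=j^2v_jR^j\ \ (j\ge1),$$
where $C_0$ is large. Let $d^c$ refer to the complex coordinates $v_1,\dots,v_n$.

**Lemma 5.1.** *The following hold with constants independent of $n$.*

*(a) $e^{-\ell}$ is comparable to the largest radius of a $J$-graph of bounded slope with the given jet.*

*(b) Along $J$-curves, $d^c\ell=*d\ell+O(1)$, $\ dd^c\ell+C\ge0$, and*
$$e^{2\ell}\lesssim|\nabla\ell|^2+(dd^c\ell+C)+1+|\nabla\tau|^2 .$$

**Proof.** Put $\hat y_0=y_0$ and $\hat y_j=jy_j$. At the minimum $\langle\hat y,y\rangle=\frac12$. So $R$ is small and $R\approx e^{-\ell}$.

For a function $F$ on the curve write $F(z)=\sum z^jZ^jF/j!$. The series of the coordinates of $x$ and of $\bar v$ solve analytic differential equations driven by $v(z)$. The commutation relation of 1.c gives
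$$Zv(z)=v'(z),\qquad\bar Zv(z)=P(z)Q(z)+S(z)v'(z),\tag{5.1}$$
where $P'=\beta P$, $S'=\alpha P$, $P(0)=1$ and $S(0)=0$.

By the abstract Cauchy–Kovalevskaya theorem [Ni], a series $v(z)$ bounded on $|z|<R$ determines a unique solution of (5.1) along any segment of length $\approx R$. This solution is analytic, so it lies on a $J$-graph of radius $\approx R$. The converse is the analytic interior estimate. This proves (a).

For (b), work in the Banach algebra with squared norm $\sum(1+j)^4|F_j|^2R^{2j}$, modulo $z^{n+1}$. There $PQ$ and $S/z$ are bounded. Write $S/z=\sum s_j(z/R)^j$, so that $\sum(1+j)|s_j|\lesssim1$.

Let $\dot y'$ and $\dot y''$ be the derivatives of $y$ along $Z$ and $\bar Z$, with $R$ frozen. Let $N$ be the forward shift on the indices $1,\dots,n$. By (5.1),
$$R\dot y_j'=\Big(\frac j{j+1}\Big)^2\hat y_{j+1}\quad(1\le j<n),\qquad\dot y''=\sum_js_jN^j\hat y+O(1).$$
The differential $\partial\ell$ on a vector $\dot y$ is $\langle\dot y,y\rangle$. The Levi form is $\mathrm{dist}(\dot y,\mathbb C\hat y)^2$. Since $\langle\dot y'',y\rangle=O(1)$, the first assertion follows.

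Let $d=\mathrm{dist}(R\dot y',\mathbb C\hat y)$ be attained at $\beta_0\hat y$. Then $\|\hat y-\beta_0N\hat y\|\lesssim d+1$. If $|\beta_0|<1$, this gives $(1-|\beta_0|)\|\hat y\|\lesssim d+1$. So in all cases there is $|\omega|\le1$ with $\|N\hat y-\omega\hat y\|\lesssim d+1$. Therefore $\|N^j\hat y-\omega^j\hat y\|\lesssim j(d+1)$, and $\mathrm{dist}(\dot y'',\mathbb C\hat y)\lesssim d+1$. As $R$ is small,
$$dd^c\ell+C\gtrsim d^2/R^2 .$$

Finally $R\,Z\ell=\beta_0/2+O(d+R)$. So the last inequality of (b) is clear unless $d$ and $\beta_0$ are both small. In that case the formula for $\dot y'$ shows that $(\hat y_j)_{j\ge2}$ is small compared with $\hat y$. Then $|y_0|+|y_1|\gtrsim1$, that is, $1/R\lesssim1+|v_1|$. Q.E.D.

**5.b. End of the proof.** Let $\ell_i$ be these functions for our charts. By (a), they differ by bounded amounts. Let $\phi_i(x,\tau)$ be a partition of unity, and put
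$$\ell=\sum\phi_i\ell_i,\qquad\varpi=\sum\phi_i\,d^c\ell_i-\sum(\ell_i-\ell)*d\phi_i .$$
By (1.1), $\Delta\phi_i=O(g)$ along $J$-curves. So along them $\varpi=*d\ell+O(\sqrt g)$ and $d\varpi\ge-Cg$.

Evaluate these expressions on $j_r$. By Proposition 4.1 with $M$ large, the same relations hold on $T$, with errors which tend to 0 after integration. Let $F$ increase from 0 to 1 on $[s-3,s+3]$, with $F'\gtrsim1$ on $[s-2,s+2]$. Stokes' formula for $\chi_r^2F(\ell)\varpi$ gives
$$\int_{|\ell-s|\le2}\chi_r^2|\nabla\ell|^2\lesssim\int_{\ell>s-3}g+\|\nabla\chi_r\|_2\,\|\chi_r\nabla\ell\|_2+o(1).$$
Since $\ell\lesssim\Lambda$, summing over $s$ gives $\|\chi_r\nabla\ell\|_2^2=O(\Lambda)$. By Proposition 4.1(a), the middle term therefore tends to 0.

Next apply Stokes' formula to $\big(\chi_r\phi_i\varphi(\ell-s)\big)^2e^{\ell_i-s}d^c\ell_i$. With Lemma 5.1(b), we get
$$\int_{|\ell-s|\le1}\chi_r^2\,(e^{2s}+|\nabla\ell|^2)\,dm\lesssim\int_{\ell>s-3}g\,dm+o(1).\tag{5.2}$$
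The constant does not depend on $n$. In the limit $r\to0$, this first gives $m\{\ell>s\}\lesssim e^{-2s}$. Since $g\in L^1$, it then gives $m\{\ell>s\}=o(e^{-2s})$, uniformly in $n$.

Consider now lifts of a segment, stopped when the slope becomes large. With probability tending to 1, $\chi_r\ge\frac12$ all along the lift, and $j_r$ solves (5.1) to order $n$ with vanishing error. By (5.2), the probability that $\ell$ crosses the level $s$ on the lift is $O(e^{-s})$.

Let $r\to0$ and then $n\to\infty$ in law. Almost every lift then carries a solution of (5.1) with radius of convergence bounded below. By the proof of Lemma 5.1(a), the lift is analytic and lies on a $J$-graph of radius $\gtrsim e^{-\ell}$.

Two independent lifts from the same $x$ start with the same jet. An arc lies on only one germ. So this germ $L_x$ depends only on $x$, and $m\{R<\rho\}=o(\rho^2)$. Lifts follow the germs, so the holonomy of the germs preserves the slices. This is the asserted symmetry. Q.E.D.

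## §6. Proof of (3.B)

**6.a. The Poincaré metric.** Continue the germs to immersed leaves. They lie in the support of $T$, so they are covered by $\mathbb D$. By Brody's lemma, the covering maps $f:\mathbb D\to X$ are uniformly Lipschitz for the Poincaré metric.

Write this metric, of curvature $-1$, as $e^{2\phi}$ times the induced one. Then $\Delta\phi=e^{2\phi}+\mathcal K$, where the Gauss curvature $\mathcal K$ is $O(g)$. By Koebe's theorem, $|\nabla\phi|\lesssim1/R$.

We may take $R$ Lipschitz along leaves. The symmetry in (3.A) allows integration by parts along leaves. Use the cutoffs $1-\varphi(R/\rho)$ and the bound $m\{R<\rho\}=o(\rho^2)$. This gives
$$0<\mathfrak a:=\int e^{2\phi}dm=-\int\mathcal K\,dm<\infty .$$

Choose $f(0)$ with law $e^{2\phi}m/\mathfrak a$, and rotate $f$ at random. By the same symmetry, the law of $f$ is invariant under $\mathrm{Aut}(\mathbb D)$. We call such random objects *stationary*. We identify 2-forms with their densities for the Poincaré area.

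Give the normal bundle of the leaf the connection induced from $\mathbb C^n$, with curvature $F$. Then
$$\mathbb E\,F=1-2\pi\,K\cdot[T]/\mathfrak a .$$
It remains to show that $\mathbb E\,F\le\frac12$.

**6.b. Sampling the nearby leaves.** Fix $f$ and a large disc in $\mathbb D$. Consider the leaves which are $\mathcal C^1$-small normal graphs $\xi$ over it, with their transverse measure $\nu$. They form a closed current $T'$. By Lusin's theorem and differentiation of measures, $T'$ has density one at almost every point of the disc.

Almost no $\xi$ vanishes anywhere. Indeed two discs which meet give a positive lower limit in (2.2), and Fatou's lemma applies. The similarity principle and Harnack's inequality then give $|\nabla\xi|+|\nabla^2\xi|\lesssim|\xi|^{9/10}$ locally.

Consequently $\xi$ solves the linearized normal equation $\bar\partial\xi=b\bar\xi$, up to $O(|\xi|^{3/2})$. Here $b$ is uniformly bounded for the Poincaré metric.

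Put $\alpha_\xi=\mathrm{Im}(\nabla\xi/\xi)$ and
$$\mathrm{Jac}(\xi,\tilde\xi)=d\log|\xi/\tilde\xi|\wedge(\alpha_\xi-\alpha_{\tilde\xi})=|\partial\log(\xi/\tilde\xi)|^2-|\bar\partial\log(\xi/\tilde\xi)|^2 .$$
The last term is bounded.

Return to the notation of 2.b, and put $l=\log|t|$. Let $W(s)$ be the $h$-mass of $\{|a_1|>e^{-s}\}$, and put $W_\xi=W(l-\log|\xi|)$. The condition $E(x,t,a)\in\mathrm{graph}\,\xi$ reads $t(Va)^\perp=\xi$, with relative error $O(|t|^{1/2})$ in $\mathcal C^1$. Up to this error, unitary invariance gives
$$\Theta'=\frac1{2\pi}\int d\big(W_\xi\,(d\vartheta-\alpha_\xi)\big)\,d\nu,\qquad\mu'=\int W_\xi\,d\nu .$$
Squaring, we obtain
$$2\pi c^{-2}\int w\,\Theta'^2=2F+\mathcal I+o(1),\qquad\mathcal I=c^{-2}\iiint w\,W_\xi'W_{\tilde\xi}'\,\mathrm{Jac}(\xi,\tilde\xi)\,dl\,d\nu\,d\nu .$$
The errors are locally uniform for each $f$, and $\mathcal I\ge-C$. Discard a set of $f$ whose probability tends to 0. Lemma 2.2 and (2.6) give
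$$\limsup_{c\to0}\mathbb E\,\mathcal I\le-2\,\mathbb E\,F.\tag{6.1}$$
The mean stays bounded if $\mathrm{Jac}$ is replaced by $|d\log(\xi/\tilde\xi)|^2$.

Take a Poisson sample of graphs $\xi$ with intensity $\nu/c$, and give each an independent mark $(a',G)$. Put $y=\xi/|a_1'|$. We use two families:

- $\mathcal Y$ consists of the sections $y$ with $|a'|\le c^{-1/200}$.
- $\mathcal Z$ consists of the sections $y/G$, thinned by the cutoff that defines $h$.

The expected number of members of $\mathcal Z$ of norm less than $e^l$ at a point is $\mu'/c$. With probability tending to 1, $y/G\in\mathcal Z$ for every $y\in\mathcal Y$. Let $e^\sigma$ be the least norm in $\mathcal Z$, attained at the origin by $y_0$.

**Lemma 6.1.** *On each compact set, $s=\log|y_0|-\sigma$ has a supremum which is bounded in probability as $c\to0$.*

**Proof.** Put $\varrho=\mu'(\cdot,e^\sigma)/c$. At each point its law is asymptotically exponential. Fix a large $A$, and let $B$ be as in Remark 2.1. Where $B\ge1-2e^{-4A}$, we have $w\gtrsim e^{-\mu'/c}$ for $\mu'\le2Ac$. Let $\chi$ be the product of $\varphi(\varrho/A)$, of $\varphi(e^{4A}(1-B))$, and of a cutoff in $\mathbb D$.

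Let $\alpha$ be $\alpha_{y_0}$ minus the form of the lowest member of $\mathcal Z$. Then $\alpha-*ds$ is bounded. The measure $d\alpha$ is carried by the curves where the two lowest members tie. By the Poisson formula, its expected total variation is given by the integral defining $\mathcal I$, with $e^{-\mu'/c}|\mathrm{Jac}|/2$ in place of $w\,\mathrm{Jac}$.

The same formula and Cauchy–Schwarz bound the energy of $\varrho$ on the support of $\chi$. The energy of $B$ is bounded by Remark 2.1. So Stokes' formula for $\chi^2\alpha/(1+s)$ gives
$$\mathbb E\int\chi^2|d\log(1+s)|^2\lesssim\mathbb E\int\big(|d\chi|^2+\chi^2+\chi^2|d\alpha|\big)\le C(A).$$

Choose at random a ray from 0 and a circle around the compact set. The expected variation of the first two factors of $\chi$ along these curves is small, for $A$ large and then $c$ small. So with high probability $\chi=1$ on both. On a short initial piece of the ray there is, with high probability, no tie, so $s=0$ there.

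The energy bound now controls $s$ on the ray and on the circle. Inside the circle, $s$ is a maximum of functions which are harmonic up to a bounded error. The maximum principle concludes. Q.E.D.

**6.c. The limit.** By Lemma 6.1 and the independence of the $G$, all of $\mathcal Y$ lies above a constant times $|y_0|$ on compact sets, with high probability. At a typical point, the tail of $a'$ shows that $\#\{y\in\mathcal Y:|y|\le Me^\sigma\}=O(M^{401})$ in probability.

Apply Harnack's inequality near the points of a fine net. Since $p=1000$, we may pass to a limit in law, with $\sum|y/y_0|^{-p}$ converging locally together with its first derivatives in $L^4$. The limit is stationary. It consists of a line bundle on $\mathbb D$, a real linear Cauchy–Riemann equation, and a non-empty family $\mathcal Y$ of solutions without zeros. In the frame given by any $y\in\mathcal Y$, the equation is
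$$\bar\partial\gamma=\beta(\bar\gamma-\gamma),\qquad|\beta|\le C.\tag{6.2}$$

Put $p_y=|y|^{-p}/\sum|\tilde y|^{-p}$. Each $y$ defines a flat connection. The average of these connections with weights $p_y$ has curvature
$$\Omega=-\frac p2\sum_{y,\tilde y}p_y\,p_{\tilde y}\,\mathrm{Jac}(y,\tilde y)\le C .$$
By the choice of the law of $G$, the number $p_y$ is the conditional probability that $y/G$ is lowest. The density of a tie between $y$ and $\tilde y$ is $p\,p_yp_{\tilde y}$.

So $-\mathcal I/2$ is the expectation of the sum defining $\Omega$, up to bounded weights which tend to 1 in probability. Jacobians are weakly continuous, and their negative parts are bounded. Fatou's lemma and (6.1) show that in the limit $\Omega$ is integrable and $\mathbb E\,\Omega\ge\mathbb E\,F$. The next lemma therefore ends the proof of (3.B).

**Lemma 6.2.** $\mathbb E\,\Omega\le\frac12$.

We use Connes' index theorem [Co], [M-S] in the following form. Take a stationary complete conformal metric on $\mathbb D$ of finite mean area, and a stationary Hermitian line bundle, both of uniformly bounded geometry. Let $\mathcal K$ and $F$ be their curvature forms. Let $\mathcal D$ be $\bar\partial$ plus a bounded stationary real linear term of order zero. Then the mean real dimension per unit area of $\ker_{L^2}\mathcal D$, minus that of $\ker_{L^2}\mathcal D^*$, is $\mathbb E(2F+\mathcal K)/2\pi$.

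**Proof.** The complex linear part of (6.2) defines a holomorphic structure. In a holomorphic frame put $\varsigma=-\frac1p\log\sum|y|^{-p}$. Each $\bar\partial\log y$ is bounded. So $\varsigma$ is superharmonic up to a bounded error on unit discs, and $\Delta\varsigma-\Omega$ is the differential of a bounded stationary form.

Convolve $\varsigma$ twice with a radial bump, to get $\varsigma_1$ and $\varsigma_2$. Then $\varsigma_2\le\varsigma+C$. The metric $e^{-2\varsigma_2}$ has curvature $\Delta\varsigma_2$, of mean $\mathbb E\,\Omega$. Multiply the Poincaré area by
$$1+\int\cosh^{-3}\mathrm{dist}(\cdot,z)\,|\Delta\varsigma_1(z)| .$$
This factor has finite mean, and its logarithm has bounded derivatives. The geometry is now bounded, and the mean of $\mathcal K$ is still $-1$.

Suppose $\mathbb E\,\Omega>\frac12$. Then the space of $L^2$ solutions of our equation has positive mean dimension per unit area. By stationarity it is infinite dimensional with positive probability. So it contains a section $\eta\ne0$ which has a zero.

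Take any $y\in\mathcal Y$ and put $\gamma=\eta/y$. Since $|y|\ge e^\varsigma\gtrsim e^{\varsigma_2}$, the function $\gamma$ is square integrable for the Poincaré area. By (6.2), it tends to 0 at infinity.

For real $\lambda\neq0$, the function $\gamma-\lambda$ also solves (6.2), so its zeros have positive index. Its degree on large circles is 0. Hence $\gamma$ omits every real $\lambda\ne0$. But $\gamma$ takes all small values near its zero. This is a contradiction. Q.E.D.

## §7. Proofs of Theorems 1 and 2

By Brody's lemma, the absence of complex lines in a compact set persists under small perturbations of $J$. So we assume that $J$ is analytic.

We use Sullivan's duality [Su]. If a linear subspace of $H^2$ contains no class of a taming form, it is annihilated by a non-zero closed positive current.

In the absence of complex lines, closed curves have genus at least 2. So by adjunction,
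$$K\cdot C+C^2>0\quad\text{for every irreducible curve }C.\tag{7.1}$$

**7.a. Taming.** Let $\overline D$ be either a closed manifold $X$ or the closure of the domain of Theorem 2. In the second case, strict pseudoconvexity shows that $\overline D$ contains no complex line either.

Suppose that $J$ is not tame near $\overline D$. Then $\overline D$ carries a null-homologous closed positive current $T\ne0$. Write $T=\sum a_i[C_i]+T_0$ as in Lemma 2.1.

Products of distinct terms are non-negative, and so is $[T_0]^2$. From $[T]\cdot[T_0]=0$ and $[T]\cdot C_i=0$ we get $[T_0]^2=0$ and $C_i^2\le0$. By (3.B) and (7.1), $K\cdot[T]>0$. This contradicts $[T]=0$.

So $J$ is tame. A taming form is positive on the complex tangent planes of $\partial D$. By Gray's stability theorem, the perturbation of $J$ has changed the contact structure only by an isotopy. Theorem 2 is proved.

**7.b. General type.** Let $X$ be closed and let $\omega$ tame $J$. We use four known facts.

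1. If $(X,\omega)$ is not minimal, or is rational or ruled, every tame $J$ has a rational curve [We]. So these cases are excluded.
2. In the remaining cases, $K^2\ge0$ and $K\cdot[\omega]\ge0$ [Ta], [Liu].
3. If $b^+>1$ and $K\ne0$, then $K$ is represented by a $J$-curve. This is Taubes' theorem [Ta], combined with deformation invariance and Gromov compactness.
4. If $K$ is torsion, then $b^-\ge b^+$ [Bau], [Li].

*Suppose that $K$ is torsion.* By fact 4, $H^2(X,\mathbb R)$ has an isotropic subspace $I$ of dimension $b^+$. Its orthogonal is negative semi-definite, so it contains no symplectic class. By duality there is a closed positive $T\ne0$ with $[T]\in I$, and so $[T]^2=0$.

By (7.1), every curve has positive square. Lemma 2.1 then shows that $T$ is diffuse. This contradicts (3.B). So $K$ is not torsion.

*Suppose that $b^+>1$.* Write $K=\sum n_iC_i$ with $n_i>0$. If $C_i^2>0$, then $K\cdot C_i\ge n_iC_i^2>0$. If $C_i^2\le0$, then $K\cdot C_i>0$ by (7.1). Hence $K^2>0$, and clearly $K\cdot[\omega]>0$.

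*Suppose that $b^+=1$.* By fact 2, $K$ lies in the closure of the forward cone, and $K\cdot[\omega]>0$. If $K^2=0$, no multiple of $K$ is symplectic. So there is a closed positive $T\ne0$ with $K\cdot[T]=0$.

Decompose $T$ as in Lemma 2.1. The class $K$ is positive on terms of positive square, by the light cone lemma. It is positive on the other curves by (7.1), and on a non-zero diffuse part of square zero by (3.B). This is a contradiction, so $K^2>0$.

Theorem 1 is proved. Q.E.D.
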